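\documentclass[a4paper,oneside,11pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\OO{\mathcal{O}}
\newcommand\mm{\mathfrak{m}}
\newcommand\SK{\operatorname{SK}_1}
\newcommand\SL{\operatorname{SL}}
\newcommand\Nrd{\operatorname{Nrd}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Div{\operatorname{Div}}
\newcommand\qi{\mathbf{i}}
\newcommand\qj{\mathbf{j}}
\newcommand\qs{\mathbf{s}}
\newcommand\qt{\mathbf{t}}

\theoremstyle{plain}
\newtheorem{IntroThe}{Theorem}
\newtheorem{IntroCor}[IntroThe]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Pro}[Def]{Proposition}
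\newtheorem{Lem}[Def]{Lemma}
\newtheorem{The}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Par}[Def]{}

\title{Infinite Reduced Whitehead Groups over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over any algebraically closed field of characteristic zero, we construct a function field in eight variables and a division algebra of degree eight over it whose reduced Whitehead group $\SK$ is infinite. Thus a simply connected simple algebraic group over the function field of a complex variety can have infinitely many $R$-equivalence classes. This gives a negative answer to the geometric form of the finiteness question for $R$-equivalence on linear groups and for the Whitehead groups of the Kneser-Tits problem. The example is explicit and defined over $\QQ$.
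\end{abstract}

{\small\textbf{\textit{MSC---}} 19B99, 16K20, 20G15, 14G05}
\tableofcontents

\section{Introduction}

\subsection*{Historical background}
Let $D$ be a central division algebra over a field $F$. Its {\em reduced Whitehead group} is
$$\SK(D)=\ker(\Nrd:D^\times\to F^\times)/[D^\times,D^\times].$$
In 1950, Wang proved that this group is trivial when $F$ is a number field and when the degree of $D$ is squarefree \cite{Wang}. The first nontrivial examples were found by Platonov in the seventies \cite{Platonov}. Shortly afterwards, Voskresenski\u{\i} identified $\SK(D)$ with the group $G(F)/R$ of $R$-equivalence classes of the algebraic group $G=\SL_1(D)$ (see \cite[\S 18.2]{Vos}). Recall that two rational points are $R$-equivalent if they are joined by a chain of rational curves defined over $F$. The group $\SK(D)$ is also the Whitehead group $W(F,G)=G(F)/G(F)^+$ of the isotropic group $G=\SL_n(D)$, $n\geq 2$, where $G(F)^+$ is generated by the rational points of the unipotent radicals of the parabolic $F$-subgroups. The study of these quotients is the Kneser-Tits problem \cite{GilleKT}.

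Over sufficiently large fields, $\SK(D)$ can be infinite. The {\em finiteness question} asks whether $G(F)/R$ is finite for every connected linear algebraic group $G$ when $F$ is finitely generated, either over its prime field (the arithmetic form) or over an algebraically closed field such as $\CC$ (the geometric form). We refer to \cite{CT11} and \cite{GilleKT} for surveys. For tori, finiteness follows from the flasque resolutions of Colliot-Th\'el\`ene and Sansuc \cite{CS77}, \cite{CGP}. Gille proved it for all connected linear groups over number fields \cite{Gille97}. Colliot-Th\'el\`ene proved it for $\SK$ of biquaternion algebras over function fields in few variables \cite{CT96}. In the geometric setting, one has the following general result.

\begin{IntroThe}[Colliot-Th\'el\`ene, Gille, Parimala \cite{CGP}]
Let $F$ be a function field in two variables over an algebraically closed field of characteristic zero, and let $G$ be a connected linear algebraic group over $F$ with no factor of type $E_8$. Then $G(F)/R$ is finite.
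\end{IntroThe}

For varieties which are not groups, Koll\'ar found smooth quartic hypersurfaces over $\QQ(t)$ with infinitely many $R$-equivalence classes \cite{Kollar}. To our knowledge, no linear algebraic group with this property was known over a field of either type.

\subsection*{Present work and open questions}
We show that the geometric form of the finiteness question has a negative answer, already for $\SK$.

\begin{IntroThe}[see Theorem \ref{Main}]
Let $k$ be an algebraically closed field of characteristic zero. There exist a finitely generated extension $F/k$ of transcendence degree $8$ and a central division algebra $D$ over $F$, which is a tensor product of three quaternion algebras, such that $\SK(D)$ has infinitely many elements of order $2$.
\end{IntroThe}

\begin{IntroCor}[see Corollary \ref{Groups}]
With the same notation, the groups $\SL_1(D)(F)/R$ and $W(F,\SL_n(D))$, $n\geq2$, are infinite. Moreover, there is a simply connected semisimple group over $k(x_1,\dots,x_8)$ with infinitely many $R$-equivalence classes.
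\end{IntroCor}

The proof goes as follows. We start from a quaternion algebra $A$ over the function field $K$ of a surface, and from the elliptic curve $J:Y^2=P(X)$, where $P(X)=X(X-1)(X-6)$. To every $\rho\in K$ such that $P(\rho)$ is the square of a pure quaternion of $A$, we attach an element $\xi(\rho)\in\SK(D)$. Translation by the point $(0,0)$ of $J$ acts by $X\mapsto 6/X$, and we prove that
$$\xi(6/\rho)=\xi(\rho)\,\xi(0),\qquad \xi(0)\neq 1.$$
The inequality is checked by reduction modulo $3$. The algebra $A$ is split by all the members of a one-parameter family of curves of genus one, and the members isogenous to $J$ provide elements $\rho$ as above. Working $5$-adically, we find for every number field $k_1$ such a $\rho$ which is conjugate to $6/\rho$ over $k_1$. So no open subgroup of $\Gal(\Qbar/\QQ)$ fixes all the $\xi(\rho)$, and there must be infinitely many of them.

Several ideas come from earlier work. The algebra $D$ is the product of $A$ with a biquaternion algebra of the kind used by Platonov \cite{Platonov}, and the control of commutators by a valuation goes back to him (see also \cite{HW}). The computation with divisors in Proposition \ref{NotTrivial} is in the style of \cite{CS77}. Producing classes from isogenies and separating them by a Galois action is the method used to prove that Griffiths groups and Chow groups modulo $n$ can be infinitely generated; see Nori \cite{Nori}, Bloch and Esnault \cite{BE}, Schoen \cite{Schoen}, Rosenschon and Srinivas \cite{RS} and Totaro \cite{Totaro}. Detecting a class by a valuation which is nontrivial on the constants, and for which an elliptic curve degenerates, is an idea of Gabber \cite[Appendix]{CT02}. No result on algebraic cycles is used below.

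The arithmetic form of the finiteness question is not settled here, because our classes are defined over larger and larger number fields (see Remark \ref{Arithmetic}). We do not know the smallest transcendence degree for which an example exists, nor whether $D$ can be a biquaternion algebra.

\subsection*{Outline of the paper}
In Section \ref{SecQuaternion}, we define the quaternion algebra $A$, exhibit its splitting fields and construct a valuation at which it is totally ramified.

In Section \ref{SecFourfold}, we let $(\ZZ/2)^2$ act on $J^4$ and study a function on this variety by reduction modulo $3$.

In Section \ref{SecAlgebra} and Section \ref{SecClasses}, we define the algebra $D$ and the elements $\xi(\rho)$, and we prove the two relations displayed above.

In Section \ref{SecGalois}, we construct the elements $\rho$ which are conjugate to $6/\rho$. The main theorem follows in Section \ref{SecMain}.

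Finally, Appendix \ref{AppGauss} contains the lemma that we use to extend valuations.

\section*{Notation}
We fix an algebraically closed field $k$ of characteristic zero and denote by $\Qbar$ the algebraic closure of $\QQ$ in $k$.

Valuations are written additively and may have any rank. We fix a valuation on $k$ which extends the $3$-adic valuation of $\QQ$. Its residue field $\kappa$ is algebraically closed of characteristic $3$. The residue class of a unit $f$ is written $\overline{f}$.

We denote by $(a,b)_E$ the quaternion algebra over a field $E$ generated by two anticommuting elements with squares $a$ and $b$. If $q$ is a pure quaternion (possibly zero) and $u,u'\in E$, then $q^2\in E$ and
\begin{equation}\label{NormFormula}
\Nrd(u+u'q)=u^2-q^2u'^2.
\end{equation}
If $A$ is an $E$-algebra and $E'/E$ is a field extension, we put $A_{E'}=A\otimes_EE'$.

If a group $\Gamma$ acts on a multiplicative abelian group $C$, then $I_\Gamma C$ is the subgroup generated by the elements $\gamma(c)/c$, so that $H_0(\Gamma,C)=C/I_\Gamma C$.

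For $\lambda\neq 0,1$, we denote by $J_\lambda$ the elliptic curve $Y^2=X(X-1)(X-\lambda)$, with origin $O$ at infinity. Translation by the point $(0,0)$ acts on the first coordinate by $X\mapsto\lambda/X$.

\section{A Quaternion Algebra Split by a Family of Quartics}\label{SecQuaternion}

\begin{Par}{\sc The quartics.}
Put $\delta=5/3$ and consider the following polynomials in a variable $w$:
$$c_0=(w^2-1)^2+\delta w,\qquad c_1=1+2\delta w^2,\qquad c_2=\delta w^3.$$
For a scalar $\theta$, define the monic quartic polynomial
\begin{equation}\label{Quartic}
\ell_\theta=c_0+\theta c_1+\theta^2c_2=(w^2-1)^2+\theta+\delta w(1+\theta w)^2.
\end{equation}
\end{Par}

\begin{Def}\label{DefK}
Let $K=k(w,x,y)$ be the quadratic extension of the rational function field $k(w,x)$ given by
$$y^2=x\big((c_1-x)^2-4c_0c_2\big).$$
Let $A=(c_0,x)_K$, with generators $\qi,\qj$ such that $\qi^2=c_0$ and $\qj^2=x$.
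\end{Def}

The right-hand side of the equation has odd degree in $x$, so it is not a square and $K$ is indeed a field.

\begin{Lem}\label{Slot}
For every $\theta\in k$, the polynomial $\ell_\theta$ is the square of a pure quaternion of $A$.
\end{Lem}
\begin{proof}
Consider the pure quaternion
$$\mathbf{r}=\frac{c_1-x}{2c_0}\,\qi+\frac{y}{2c_0x}\,\qi\qj.$$
It anticommutes with $\qj$, and we have
$$\qi\mathbf{r}+\mathbf{r}\qi=c_1-x,\qquad \mathbf{r}^2=\frac{(c_1-x)^2-y^2/x}{4c_0}=c_2.$$
Choose a square root of $\theta$ in $k$. Then
$$(\qi+\sqrt{\theta}\,\qj+\theta\,\mathbf{r})^2=c_0+\theta x+\theta(c_1-x)+\theta^2c_2=\ell_\theta.\qedhere$$
\end{proof}

\begin{Rem}
This is an instance of a known construction, which attaches to a binary quartic form a quaternion algebra on the Jacobian of the associated curve of genus one (see \cite{HH}). Here the form is $c_0Z_0^4+c_1Z_0^2Z_1^2+c_2Z_1^4$, over the field $k(w)$.
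\end{Rem}

\begin{Lem}\label{ValuationK}
The valuation of $k$ extends to a valuation $v$ on $K$, with residue field $\kappa$, such that $v(c_0)$ and $v(x)$ are linearly independent in the $\FF_2$-vector space $v(K^\times)/2v(K^\times)$.
\end{Lem}
\begin{proof}
Write $x=\delta x'$. Extend the valuation of $k$ to the Gauss valuation of $k(w,x')$, with residue field $\kappa(w,x')$. Since $\delta$ has negative value, the elements $c_0/\delta$, $c_1/\delta$, $c_2/\delta$ reduce to $w$, $2w^2$, $w^3$. Hence $y^2/\delta^3$ reduces to
$$x'\big((2w^2-x')^2-4w^4\big)=x'^2(x'-4w^2),$$
which is not a square in $\kappa(w,x')$. As $\delta$ is a square in $k$, the Gauss valuation extends to a valuation $v_1$ on $K$ with residue field $\kappa_1=\kappa(w,x',\sqrt{x'-4w^2})$.

The element $x'-4w^2=-4w^2(1-x'/(4w^2))$ is a square in $\kappa((w))((x'))$, so $\kappa_1$ embeds in this field. We obtain a valuation $v_2$ on $\kappa_1$, trivial on $\kappa$ and with residue field $\kappa$, whose value group is free abelian with basis $v_2(w),v_2(x')$. Let $v$ be the composite of $v_1$ and $v_2$.

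Suppose that $v(c_0^mx^n)\in 2v(K^\times)$. Since $\delta$ is a square, we have $v((c_0/\delta)^mx'^n)=2v(f)$ for some $f\in K^\times$. Then $f$ is a unit for $v_1$ and $mv_2(w)+nv_2(x')=2v_2(\overline{f})$. So $m$ and $n$ are even.
\end{proof}

\section{A Biquadratic Action on an Abelian Fourfold}\label{SecFourfold}

\begin{Par}{\sc The action.}\label{Action}
Let $J=J_6$ be the elliptic curve over $\QQ$ with equation
$$Y^2=P(X),\qquad P(X)=X(X-1)(X-6).$$
Let $B=J^4$, with projections $Q_1,Q_2,U_1,U_2:B\to J$. Define two automorphisms of $B$ by
\begin{align*}
\sigma&:(Q_1,Q_2,U_1,U_2)\mapsto(U_2-U_1-Q_1,\;U_1-U_2-Q_2,\;U_1,\;U_2),\\
\tau&:(Q_1,Q_2,U_1,U_2)\mapsto(Q_2,\;Q_1,\;U_2,\;U_1).
\end{align*}
They are distinct commuting involutions, so they generate a group $\Gamma\simeq(\ZZ/2)^2$. We denote by $L=K(B)$ the function field of $B$ over $K$. The group $\Gamma$ acts faithfully on $L$ and trivially on $K$. We view $Q_1,Q_2,U_1,U_2$ as points of $J(L)$.

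Define a group homomorphism $\Phi:K(J)^\times\to L^\times$ by
\begin{equation}\label{DefPhi}
\Phi(f)=\frac{\sigma(f(Q_1))}{f(Q_1)}\cdot\frac{\tau(f(U_1))}{f(U_1)}=\frac{f(U_2-U_1-Q_1)\,f(U_2)}{f(Q_1)\,f(U_1)}.
\end{equation}
The first expression shows that $N_{L/L^\Gamma}(\Phi(f))=1$.
\end{Par}

\begin{Lem}\label{Abel}
For every $\rho\in K$, there exist $u,u'\in L$ such that $\Phi(X-\rho)=u^2-P(\rho)u'^2$. In particular, $\Phi(X)=h^2$ for some $h\in L^\times$.
\end{Lem}
\begin{proof}
Let $S_1,\dots,S_4\in J(L)$ be the points $Q_1$, $U_2-U_1-Q_1$, $U_1$, $-U_2$. They are different from $O$ and their sum is zero. So there is a function on $J_L$ with divisor $\sum_r(S_r)-4(O)$. After scaling, it has the form $X^2+\alpha X+\beta+\beta' Y$ with $\alpha,\beta,\beta'\in L$. Multiply it by its image under $Y\mapsto -Y$. Comparing divisors and leading coefficients, we get the identity
$$(X^2+\alpha X+\beta)^2-\beta'^2P(X)=\prod_{r=1}^4\big(X-X(S_r)\big)$$
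in $L[X]$. Now substitute $\rho$ for $X$. By \eqref{DefPhi}, the right-hand side becomes the product of $\Phi(X-\rho)$ with the square of $(X(Q_1)-\rho)(X(U_1)-\rho)\in L^\times$. This proves the first assertion. The second one is the case $\rho=0$.
\end{proof}

We fix such an element $h$ from now on.

\begin{Par}{\sc Reduction modulo $3$.}\label{Reduction}
Let $\mathcal{J}$ be the smooth locus of the projective cubic $Y^2=P(X)$ over $\ZZ_{(3)}$. It is a commutative group scheme with generic fiber $J$ (see \cite[Theorem IV.5.3]{Silverman}). Its fiber over $\kappa$ is the smooth locus of the nodal cubic $Y^2=X^2(X-1)$. The function
$$z=\frac{Y-\sqrt{-1}\,X}{Y+\sqrt{-1}\,X}$$
identifies this fiber with the group $\Gm$, and on it we have
\begin{equation}\label{NodalX}
X=\frac{-4z}{(1-z)^2}.
\end{equation}

Let $\OO_v\subset K$ be the ring of the valuation $v$ of Lemma \ref{ValuationK}. Apply Lemma \ref{Gauss} to the fourth tensor power of $\OO_v[X,Y]/(Y^2-P(X))$ over $\OO_v$. It shows that the local ring of $\mathcal{J}^4_{\OO_v}$ at the generic point of its closed fiber is a valuation ring of $L$. The corresponding valuation, still denoted by $v$, extends the valuation of $K$ and satisfies $v(L^\times)=v(K^\times)$. Its residue field is
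$$\overline{L}=\kappa(T)=\kappa(z_1,z_2,u_1,u_2),$$
where $T=\Gm^4$ and the characters $z_1,z_2,u_1,u_2$ correspond to $Q_1,Q_2,U_1,U_2$.

The formulas of \ref{Action} define an action of $\Gamma$ on $\mathcal{J}^4$. Hence $v$ is $\Gamma$-invariant, and $\Gamma$ acts on $\overline{L}$ by
\begin{align*}
\sigma&:(z_1,z_2,u_1,u_2)\mapsto\Big(\frac{u_2}{u_1z_1},\frac{u_1}{u_2z_2},u_1,u_2\Big),\\
\tau&:(z_1,z_2,u_1,u_2)\mapsto(z_2,z_1,u_2,u_1).
\end{align*}
\end{Par}

\begin{Pro}\label{NotTrivial}
The element $h$ is a unit for $v$, and $\overline{h}\notin\{\pm1\}\cdot I_\Gamma\overline{L}^\times$.
\end{Pro}
\begin{proof}
The functions $X(Q_1)$ and $X(U_1)$ are units, hence so are $\Phi(X)$ and $h$. We have
$$\frac{\sigma(z_1)}{z_1}\cdot\frac{\tau(u_1)}{u_1}=\Big(\frac{u_2}{u_1z_1}\Big)^2=\sigma(z_1)^2.$$
By \eqref{DefPhi} and \eqref{NodalX}, it follows that
$$\overline{h}=\pm\,\sigma(z_1)\cdot\frac{1-z_1}{\sigma(1-z_1)}\cdot\frac{1-u_1}{\tau(1-u_1)}\equiv\pm z_1\pmod{I_\Gamma\overline{L}^\times}.$$
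So we have to prove that neither $z_1$ nor $-z_1$ is trivial in $H_0(\Gamma,\overline{L}^\times)$.

Since $\kappa[T]$ is factorial, we have an exact sequence of $\Gamma$-modules
$$1\to\kappa[T]^\times\to\overline{L}^\times\to\Div(T)\to 0,$$
and therefore an exact sequence
$$H_1(\Gamma,\Div(T))\xrightarrow{\ \partial\ }H_0(\Gamma,\kappa[T]^\times)\longrightarrow H_0(\Gamma,\overline{L}^\times).$$
The module $\Div(T)$ is a permutation module. By Shapiro's lemma, its first homology group is generated by the cycles $[\gamma]\otimes Z$, where $Z$ is a prime divisor fixed by $\gamma\in\Gamma\setminus\{1\}$. If $f$ is an equation of $Z$, then $\partial$ sends this cycle to the class of the unit $\varepsilon=\gamma(f)/f$. Note that $\varepsilon\,\gamma(\varepsilon)=1$.

Every unit of $\kappa[T]$ can be written uniquely as $\varepsilon=c\,z_1^{m_1}z_2^{m_2}u_1^{n_1}u_2^{n_2}$ with $c\in\kappa^\times$. Put
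$$\psi(\varepsilon)=m_1+m_2\in\ZZ/2.$$
The homomorphism $\psi$ is $\Gamma$-invariant, so it factors through $H_0(\Gamma,\kappa[T]^\times)$. From \ref{Reduction} we compute that:
\begin{itemize}
\item the exponent of $z_1$ in $\varepsilon\,\tau(\varepsilon)$ is $m_1+m_2$;
\item the exponent of $u_2$ in $\varepsilon\,\sigma(\varepsilon)$ is $m_1-m_2+2n_2$;
\item the exponent of $z_1$ in $\varepsilon\,\sigma\tau(\varepsilon)$ is $m_1-m_2$.
\end{itemize}
Thus $\psi(\varepsilon)=0$ whenever $\varepsilon\,\gamma(\varepsilon)=1$ for some $\gamma\neq1$, and so $\psi$ vanishes on the image of $\partial$. Since $\psi(\pm z_1)=1$, the result follows.
\end{proof}

\section{The Division Algebra}\label{SecAlgebra}

\begin{Def}\label{DefD}
Let $s,t$ be two indeterminates, on which $\Gamma$ acts trivially. Put
$$M=L(s,t),\qquad F=M^\Gamma.$$
Choose nonzero elements $\sqrt{a},\sqrt{b}$ of $\QQ(B)$ such that $\sigma$ changes the sign of $\sqrt{a}$ and fixes $\sqrt{b}$, while $\tau$ fixes $\sqrt{a}$ and changes the sign of $\sqrt{b}$. Their squares $a,b$ lie in $F$, and $M=F(\sqrt{a},\sqrt{b})$. We define
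$$D=A_F\otimes_F(a,s)_F\otimes_F(b,t)_F.$$
\end{Def}

The field $F$ is finitely generated over $k$, of transcendence degree $2+4+2=8$.

\begin{Par}{\sc Monomials.}\label{Monomials}
Let $\sqrt{a},\qs$ and $\sqrt{b},\qt$ be the generators of the last two factors, so that $\qs^2=s$ and $\qt^2=t$. Then $M$ is a subfield of $D$, with centralizer $A_M$. The elements $\qs$ and $\qt$ commute with each other and with $A$, and conjugation by them induces $\sigma$ and $\tau$ on $M$. The sixteen {\em monomials}
$$\mu=\qi^{n_1}\qj^{n_2}\qs^{n_3}\qt^{n_4},\qquad n_1,\dots,n_4\in\{0,1\},$$
form a basis of $D$ as a left $M$-vector space.

Extend the valuation $v$ of \ref{Reduction} to $M$ by the formula
$$v\Big(\sum f_{mn}s^mt^n\Big)=\min_{f_{mn}\neq0}\big(v(f_{mn}),m,n\big),$$
with values in the lexicographically ordered group $\Delta=v(K^\times)\times\ZZ\times\ZZ$. This valuation is $\Gamma$-invariant and has residue field $\overline{L}$. Since $F$ contains $K(s,t)$, we have $v(F^\times)=v(M^\times)=\Delta$. By Lemma \ref{ValuationK}, the values of $c_0,x,s,t$ are linearly independent in $\Delta/2\Delta$.
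\end{Par}

\begin{Pro}\label{Commutators}
The algebra $D$ is a division algebra. If a unit $f$ of $(M,v)$ lies in $[D^\times,D^\times]$, then $\overline{f}\in\{\pm1\}\cdot I_\Gamma\overline{L}^\times$.
\end{Pro}
\begin{proof}
The elements $f\mu$, where $f\in M^\times$ and $\mu$ is a monomial, form a subgroup $N$ of $D^\times$. Since $v$ is $\Gamma$-invariant, the formula
$$v(f\,\qi^{n_1}\qj^{n_2}\qs^{n_3}\qt^{n_4})=v(f)+\tfrac12\,v(c_0^{n_1}x^{n_2}s^{n_3}t^{n_4})$$
defines a homomorphism $N\to\frac12\Delta$. Distinct monomials have distinct values modulo $\Delta$. So every nonzero element $\sum_\mu f_\mu\mu$ of $D$ has a unique term of least value, which we call its leading term.

Let $V\subset M^\times$ be the group of units with residue $1$. It is a normal subgroup of $N$. Let $d,d'$ be nonzero elements of $D$, and expand the product $dd'$. The product of the two leading terms has strictly smaller value than any other product of terms. Therefore $dd'\neq0$, and the leading term of $dd'$ is the product of the leading terms, up to a factor in $V$. Hence $D$ is a division algebra, and taking leading terms defines a homomorphism
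$$D^\times\to N/V.$$

The units of $M$ map onto a subgroup of $N/V$ which we identify with $\overline{L}^\times$. Since $v(F^\times)=v(M^\times)$, the group $N/V$ is generated by $\overline{L}^\times$, by the image of $F^\times$, which is central, and by $\qi,\qj,\qs,\qt$. These generators normalize the subgroup $\{\pm1\}\cdot I_\Gamma\overline{L}^\times$, and any two of them commute modulo this subgroup. So it contains the commutator subgroup of $N/V$, and the second assertion follows.
\end{proof}

\section{Elements of the Reduced Whitehead Group}\label{SecClasses}

\begin{Par}{\sc Reduced norms of norm one.}\label{Bracket}
The quaternion algebra $A_L$ is a subring of $D$, hence a division algebra. Let $g\in\Nrd(A_L^\times)$ be such that $N_{L/L^\Gamma}(g)=1$, and choose $d\in A_L^\times$ with reduced norm $g$. The element $d$ lies in a maximal subfield of $A_M$, which is also a maximal subfield of $D$. By transitivity of field norms,
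$$\Nrd_D(d)=N_{M/F}(g)=1.$$
We denote by $\langle g\rangle\in\SK(D)$ the class of $d$.

This class does not depend on the choice of $d$. Indeed, an element of reduced norm $1$ in $A_L$ lies in a quadratic subfield, so it is a commutator in $A_L^\times$ by Hilbert's Theorem 90 and the Skolem-Noether theorem. Clearly $\langle gg'\rangle=\langle g\rangle\langle g'\rangle$.
\end{Par}

\begin{Lem}\label{Trivial}
If $f\in K(J)^\times$ is a reduced norm from $A_{K(J)}$, then $\Phi(f)\in\Nrd(A_L^\times)$ and $\langle\Phi(f)\rangle=1$.
\end{Lem}
\begin{proof}
Pulling back along $Q_1$ and $U_1$, we find $d,d'\in A_L^\times$ with reduced norms $f(Q_1)$ and $f(U_1)$. The element
$$(\qs\,d\,\qs^{-1}d^{-1})\,(\qt\,d'\,\qt^{-1}d'^{-1})$$
belongs to $A_L^\times$ and has reduced norm $\Phi(f)$. It is a product of two commutators of $D^\times$.
\end{proof}

\begin{Def}
An element $\rho\in K$ is {\em admissible} if $P(\rho)$ is the square of a pure quaternion of $A$. In this case $\Phi(X-\rho)\in\Nrd(A_L^\times)$, by Lemma \ref{Abel} and \eqref{NormFormula}, and we put
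$$\xi(\rho)=\langle\Phi(X-\rho)\rangle\in\SK(D).$$
\end{Def}

Note that $0$ is admissible, since $P(0)=0$.

\begin{Pro}\label{Relations}
\begin{enumerate}
\item For every admissible $\rho$, we have $\xi(\rho)^2=1$.
\item If $\rho\neq0$ is admissible, then so is $6/\rho$, and $\xi(6/\rho)=\xi(\rho)\,\xi(0)$.
\item We have $\xi(0)\neq1$.
\end{enumerate}
\end{Pro}
\begin{proof}
\begin{enumerate}
\item Apply Lemma \ref{Trivial} to $(X-\rho)^2$.
\item We have $P(6/\rho)=(6/\rho^2)^2P(\rho)$, so $6/\rho$ is admissible. In $K(J)$, we compute
$$X(X-\rho)(X-6/\rho)=P(X)-(\rho-7+6/\rho)X^2=Y^2-P(\rho)(X/\rho)^2.$$
This is a reduced norm by \eqref{NormFormula}. Lemma \ref{Trivial} gives $\xi(0)\,\xi(\rho)\,\xi(6/\rho)=1$, and we conclude with the first assertion.
\item The central element $h$ of $A_L$ has reduced norm $h^2=\Phi(X)$. So $\xi(0)$ is the class of $h$. By Proposition \ref{NotTrivial} and Proposition \ref{Commutators}, the element $h$ does not lie in $[D^\times,D^\times]$.\qedhere
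\end{enumerate}
\end{proof}

\begin{Par}{\sc Automorphisms of the ground field.}\label{Equivariance}
Let $\pi$ be a field automorphism of $k$. All our data are defined over $\QQ$. Hence $\pi$ extends to an automorphism of $M$ which fixes $w,x,y,s,t$ and every element of $\QQ(B)$. This extension commutes with $\Gamma$ and fixes $c_0$. So the formula
$$\pi\Big(\sum_\mu f_\mu\mu\Big)=\sum_\mu\pi(f_\mu)\mu$$
defines a ring automorphism of $D$. It preserves $A$ and $A_L$ and commutes with the reduced norms. In particular it acts on $\SK(D)$. If $\rho$ is admissible, then so is $\pi(\rho)$, and
\begin{equation}\label{EqEquivariance}
\pi(\xi(\rho))=\xi(\pi(\rho)).
\end{equation}
\end{Par}

\section{Isogenies and Galois Action}\label{SecGalois}

This section is devoted to the following statement.

\begin{Pro}\label{Conjugate}
For every number field $k_1\subset\Qbar$, there exist a nonzero admissible element $\rho\in\Qbar(w)$ and an automorphism $\pi\in\Gal(\Qbar/k_1)$ such that $\pi(\rho)=6/\rho$.
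\end{Pro}

Here $\pi$ acts on $\Qbar(w)$ through the coefficients. We first prove three lemmas. Fix an embedding of $\Qbar$ in an algebraic closure $\Qbar_5$ of $\QQ_5$.

\begin{Par}{\sc Tate curves.}\label{Tate}
We use the following facts (see \cite{Tate} and \cite[Chapter V]{Silverman}). An elliptic curve over $\Qbar_5$ with non-integral invariant $j$ is isomorphic to a Tate curve $\Gm/q^\ZZ$, where $q=j^{-1}+744j^{-2}+\cdots$ is a power series in $j^{-1}$ with integer coefficients. The points with nonsingular reduction on a minimal Weierstrass model are the classes of the units. If $q'^{\,n}=q^n$ for some $n\geq1$, then the $n$-th power map induces an isogeny $\Gm/q'^{\,\ZZ}\to\Gm/q^\ZZ$.

Recall also that
\begin{equation}\label{jInvariant}
j(J_\lambda)=256\,\frac{(\lambda^2-\lambda+1)^3}{\lambda^2(\lambda-1)^2}=256\,\frac{(\nu+1)^3}{\nu},\qquad\text{where }\nu=\frac{(\lambda-1)^2}{\lambda}.
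\end{equation}
In particular $j(J)$ is not an algebraic integer, so $J$ has no complex multiplication \cite[Theorem II.6.1]{Silverman}.
\end{Par}

\begin{Lem}\label{Isogeny}
Let $E$ be a finite extension of $\QQ_5$ and let $\zeta\in E$ be a root of unity of odd order. There exist $\lambda\in E\cap\Qbar$ with $\lambda\equiv1+5\zeta\pmod{25}$ and an isogeny $\varphi:J_\lambda\to J$ over $\Qbar$ such that $\varphi(0,0)=(0,0)$.
\end{Lem}
\begin{proof}
Let $\lambda\neq1$ be congruent to $1$ modulo $5$. By \eqref{jInvariant}, the Tate parameter of $J_\lambda$ has the form $q_\lambda=g(\lambda-1)^2$, for a fixed power series
$$g(Z)\in\frac{Z}{16}\,\big(1+Z\,\ZZ_5[[Z]]\big).$$
The Legendre equation of $J_\lambda$ reduces to the nodal cubic $Y^2=X(X-1)^2$, so it is minimal, and $(0,0)$ has nonsingular reduction. This point has order $2$, so it corresponds to $-1\in\Gm/q_\lambda^\ZZ$.

The series $g$ has an inverse $g^{-1}\in\ZZ_5[[Z]]$ for composition. Put
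$$\lambda=1+g^{-1}(\zeta g(5))\in E.$$
Then $\lambda\equiv1+5\zeta\pmod{25}$ and $q_\lambda=\zeta^2q_6$. Let $n$ be the order of $\zeta$. The $n$-th power map induces an isogeny $\varphi:J_\lambda\to J_6=J$, and it sends $-1$ to $-1$ because $n$ is odd. Finally, a curve isogenous to $J$ has algebraic $j$-invariant. So $\lambda\in\Qbar$, and $\varphi$ is defined over $\Qbar$.
\end{proof}

\begin{Lem}\label{Jacobi}
For all large enough $f$, the field $\FF$ with $5^f$ elements contains an element $\omega\neq0,\pm2$ such that $\omega^2-4$ has odd order in $\FF^\times$, and neither $\omega+2$ nor $\omega-2$ is a square.
\end{Lem}
\begin{proof}
Let $m$ be the largest power of $2$ dividing $5^f-1$. It is four times the largest power of $2$ dividing $f$, so $m\leq4f$. The elements of odd order in $\FF^\times$ are the $m$-th powers. They are squares, so the condition on $\omega-2$ follows from the other two.

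Let $\eta$ be the quadratic character of $\FF^\times$. The number of $\omega\neq\pm2$ such that $\omega^2-4$ is an $m$-th power and $\omega+2$ is not a square equals
$$\frac{1}{2m}\sum_{\chi^m=1}\ \sum_{\omega\neq\pm2}\chi(\omega-2)\,\chi(\omega+2)\,\big(1-\eta(\omega+2)\big).$$
Expanding the last factor gives $2m$ sums over $\omega$. One of them involves only trivial characters and equals $5^f-2$. The others are Jacobi sums, up to a root of unity, and have absolute value at most $5^{f/2}$ (see \cite[Chapter 8]{IR}). So our number is at least $(5^f-2)/(8f)-5^{f/2}$, which exceeds $1$ for large $f$.
\end{proof}

\begin{Par}{\sc Cross-ratios.}
For four distinct scalars $e_1,\dots,e_4$, we use the cross-ratio
\begin{equation}\label{CrossRatio}
\lambda=\frac{(e_4-e_2)(e_3-e_1)}{(e_4-e_1)(e_3-e_2)}.
\end{equation}
Exchanging $e_3$ and $e_4$ replaces $\lambda$ with $1/\lambda$. A direct computation gives
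\begin{equation}\label{Nu}
\frac{(\lambda-1)^2}{\lambda}=\frac{(e_1-e_2)^2(e_3-e_4)^2}{(e_1-e_3)(e_1-e_4)(e_2-e_3)(e_2-e_4)}.
\end{equation}
\end{Par}

\begin{Lem}\label{Monodromy}
Let $k_1\subset\Qbar$ be a number field. There exist $\theta\in\Qbar$, an ordering $e_1,\dots,e_4$ of the roots of $\ell_\theta$, and $\pi\in\Gal(\Qbar/k_1)$ with the following properties.
\begin{enumerate}
\item The roots are distinct, and $\pi$ permutes them as $(e_1\,e_2)(e_3\,e_4)$.
\item If $\lambda$ is the cross-ratio \eqref{CrossRatio}, there is an isogeny $\varphi:J_\lambda\to J$ such that $\varphi(0,0)=(0,0)$.
\end{enumerate}
\end{Lem}
\begin{proof}
We first factor the quartics $5$-adically. Let $\mathcal{R}$ be the $5$-adic completion of a polynomial ring $\ZZ_5[Z]$. By \eqref{Quartic}, the polynomial $\ell_{5Z}\in\mathcal{R}[w]$ is congruent to $(w-1)^2(w+1)^2$ modulo $5$. By Hensel's lemma, $\ell_{5Z}=\ell^+\ell^-$ with
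$$\ell^\pm=(w-p_\pm)^2-5r_\pm,\qquad p_\pm,r_\pm\in\mathcal{R},\qquad p_\pm\equiv\pm1\pmod5.$$
Evaluate at $w=\pm1$. On the one hand, \eqref{Quartic} gives $\ell_{5Z}(\pm1)\equiv5(Z\pm\frac13)$ modulo $25$. On the other hand, $\ell^\pm(\pm1)\equiv-5r_\pm$ modulo $25$ and $\ell^\mp(\pm1)\equiv4$ modulo $5$. Since $-4\equiv1$ and $\frac13\equiv2$ modulo $5$, we get
\begin{equation}\label{rpm}
r_\pm\equiv Z\pm2\pmod5.
\end{equation}
The resultant $\operatorname{Res}(\ell^+,\ell^-)$ is congruent to $16$ modulo $5$. So
$$H=\frac{16\,r_+r_-}{\operatorname{Res}(\ell^+,\ell^-)}$$
belongs to $\mathcal{R}$, and $H\equiv Z^2-4$ modulo $5$. Let $\alpha\in\Qbar_5$ be an integral element whose residue is not $\pm2$. The roots of $\ell_{5\alpha}$ are
$$e_1,e_2=p_+(\alpha)\pm\sqrt{5r_+(\alpha)},\qquad e_3,e_4=p_-(\alpha)\pm\sqrt{5r_-(\alpha)}.$$
They are distinct and, by \eqref{Nu}, their cross-ratio $\lambda$ satisfies
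\begin{equation}\label{NuH}
(\lambda-1)^2/\lambda=25\,H(\alpha).
\end{equation}

We now choose $\alpha$. Let $E\subset\Qbar_5$ be a finite extension of $\QQ_5$ containing $k_1$ and $\sqrt5$. Enlarging $E$, we may assume that its residue field contains an element $\omega$ as in Lemma \ref{Jacobi}. Since $\omega^2-4$ has odd order, there is a root of unity $\zeta\in E$ of odd order with $\overline{\zeta}{}^{\,2}=\omega^2-4$. Let $\lambda_0\in E\cap\Qbar$ be given by Lemma \ref{Isogeny} for this $\zeta$. The equation
$$H(\alpha)=\frac{(\lambda_0-1)^2}{25\,\lambda_0}$$
reduces to $\overline{\alpha}^2-4=\omega^2-4$, and $\omega\neq0$ is a simple root of this reduction. By Hensel's lemma, the equation has an integral solution $\alpha\in E$ with $\overline{\alpha}=\omega$. Put $\theta=5\alpha$. By \eqref{NuH}, the cross-ratio $\lambda$ equals $\lambda_0$ or $1/\lambda_0$. Exchanging $e_3$ and $e_4$ if necessary, we have $\lambda=\lambda_0$. This gives the second property.

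Next, we check that $\theta$ is algebraic. The invariant $j(J_\lambda)$ is a symmetric function of the four roots, so it is the value at $\theta$ of a rational function with coefficients in $\QQ$. This function is not constant, by \eqref{jInvariant} and \eqref{NuH}, because $H$ takes infinitely many values. Its value at $\theta$ is algebraic, so $\theta$ and the $e_r$ lie in $\Qbar$.

Finally, by \eqref{rpm}, the residues of $r_+(\alpha)$ and $r_-(\alpha)$ are the non-squares $\omega+2$ and $\omega-2$. Since $\sqrt5\in E$, each of the two elements $\sqrt{5r_\pm(\alpha)}$ generates the unramified quadratic extension of $E$. An element of $\Gal(\Qbar_5/E)$ which is nontrivial on this extension permutes the roots as $(e_1\,e_2)(e_3\,e_4)$. We let $\pi$ be its restriction to $\Qbar$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Conjugate}]
Take $\theta$, $e_1,\dots,e_4$, $\pi$, $\lambda$ and $\varphi$ as in Lemma \ref{Monodromy}. The automorphism $\pi$ fixes $\lambda$, by \eqref{CrossRatio}.

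Since $\varphi$ commutes with $-1$, it has the form $\varphi(X,Y)=(R(X),S(X)Y)$ with $R,S\in\Qbar(X)$ and $R$ nonconstant. Since $\varphi(0,0)=(0,0)$, it also commutes with the translations by $(0,0)$. Thus
\begin{equation}\label{EqR}
P(R(X))=S(X)^2X(X-1)(X-\lambda),\qquad R(\lambda/X)=6/R(X).
\end{equation}
The curve $J$ has no complex multiplication, so $\operatorname{Hom}(J_\lambda,J)\simeq\ZZ$. The conjugate of $\varphi$ by $\pi$ lies in this group and has the same degree as $\varphi$, so it equals $\pm\varphi$. Hence $\pi$ fixes $R$.

Now put
$$m(w)=\frac{(w-e_2)(e_3-e_1)}{(w-e_1)(e_3-e_2)},\qquad\rho=R(m(w))\in\Qbar(w)^\times.$$
The function $m$ sends $e_1,e_2,e_3,e_4$ to $\infty,0,1,\lambda$. So $m(m-1)(m-\lambda)$ has odd order at the four points $e_r$ and even order at every other point of the projective line. The same holds for $\ell_\theta$, and the quotient of these two functions is therefore a square in $\Qbar(w)$. By \eqref{EqR}, the element $P(\rho)$ is the product of $\ell_\theta$ with a square. Lemma \ref{Slot} shows that $\rho$ is admissible.

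Finally, we have
$$\pi(m)=\frac{(w-e_1)(e_4-e_2)}{(w-e_2)(e_4-e_1)}=\frac{\lambda}{m}.$$
Hence $\pi(\rho)=R(\lambda/m)=6/\rho$, by \eqref{EqR}.
\end{proof}

\section{The Infiniteness Theorem}\label{SecMain}

\begin{The}\label{Main}
Let $k$ be an algebraically closed field of characteristic zero, and let $F$ and $D$ be as in Definition \ref{DefD}. Then $D$ is a central division algebra of degree $8$ over a function field in $8$ variables over $k$, and $\SK(D)$ has infinitely many elements of order $2$.
\end{The}
\begin{proof}
The algebra $D$ is a division algebra by Proposition \ref{Commutators}. Let $\Xi\subset\SK(D)$ be the set of the elements $\xi(\rho)$, for $\rho\in\Qbar(w)$ admissible. By Proposition \ref{Relations}.1, it suffices to prove that $\Xi$ is infinite.

Suppose that $\Xi=\{\xi(\rho_1),\dots,\xi(\rho_n)\}$. Choose a number field $k_1$ such that $\rho_1,\dots,\rho_n$ lie in $k_1(w)$. Let $\rho$ and $\pi\in\Gal(\Qbar/k_1)$ be given by Proposition \ref{Conjugate}, and extend $\pi$ to an automorphism of $k$. By \eqref{EqEquivariance}, it fixes every element of $\Xi$, and in particular $\xi(\rho)$. Using Proposition \ref{Relations}.2, we obtain
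$$\xi(\rho)=\pi(\xi(\rho))=\xi(6/\rho)=\xi(\rho)\,\xi(0).$$
Hence $\xi(0)=1$, which contradicts Proposition \ref{Relations}.3.
\end{proof}

\begin{Cor}\label{Groups}
Keep the previous notation.
\begin{enumerate}
\item The group $\SL_1(D)(F)/R$ is infinite.
\item For every $n\geq2$, the Whitehead group $W(F,\SL_n(D))$ is infinite.
\item There is a simply connected semisimple group $G'$ over $F'=k(x_1,\dots,x_8)$ such that $G'(F')/R$ is infinite.
\end{enumerate}
\end{Cor}
\begin{proof}
The groups in the first two assertions are isomorphic to $\SK(D)$, by Voskresenski\u{\i}'s theorem \cite[\S 18.2]{Vos} and by the Dieudonn\'e determinant (see \cite{GilleKT}), respectively.

For the third one, let $x_1,\dots,x_8$ be a transcendence basis of $F/k$, and let $G'$ be the Weil restriction of $G=\SL_1(D)$ from $F$ to $F'$. It is semisimple and simply connected, and $G'(F')=G(F)$. An $F'$-morphism from an open subset $U$ of the affine line to $G'$ is an $F$-morphism $U_F\to G$. So $G'(F')/R$ maps onto $G(F)/R$.
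\end{proof}

\begin{Rem}\label{Arithmetic}
Definition \ref{DefK} and Definition \ref{DefD} make sense with a number field $k_1$ in place of $k$. They give a division algebra $D_{k_1}$ whose center is finitely generated over $\QQ$. For $k=\Qbar$, the group $\SK(D)$ is the filtered colimit of the groups $\SK(D_{k_1})$. So Theorem \ref{Main} shows that the orders of these groups are not bounded as $k_1$ varies. It does not show that any one of them is infinite.
\end{Rem}

\appendix
\section{Gauss Valuations}\label{AppGauss}

The following standard lemma was used in \ref{Reduction}. For a polynomial ring, it gives the usual Gauss valuation.

\begin{Lem}\label{Gauss}
Let $\OO$ be a valuation ring with maximal ideal $\mm$. Let $C$ be a commutative $\OO$-algebra which is free as an $\OO$-module, and assume that $C/\mm C$ is a domain. Then $C$ is a domain, and $C_{\mm C}$ is a valuation ring dominating $\OO$. It has the same value group as $\OO$, and its residue field is the fraction field of $C/\mm C$.
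\end{Lem}
\begin{proof}
Fix a basis of $C$ over $\OO$. For $f\in C$ nonzero, let $v(f)$ be the least value of a coordinate of $f$. We can write $f=cf_0$, where $c\in\OO$ has value $v(f)$ and $f_0\notin\mm C$. The complement of $\mm C$ is closed under products. Hence the product of two nonzero elements $f,f'$ is nonzero, and $v(ff')=v(f)+v(f')$. So $C$ is a domain and $v$ extends to a valuation on its fraction field, with the same value group as $\OO$.

Every nonzero element of the fraction field has the form $cf_0/f_0'$, with $c$ in the fraction field of $\OO$ and $f_0,f_0'\in C\setminus\mm C$. Its value is nonnegative exactly when $c\in\OO$. So the ring of $v$ is $C_{\mm C}$, and the assertion on the residue field follows.
\end{proof}

\end{document}
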